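\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newenvironment{pf}[1][Proof]{\par\noindent\emph{#1}: }{\hfill$\square$\par\medskip}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\GIN}{GIN}
\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\antist}{ast}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}

\title{Algebraic Shifting and Embeddability:\\ the Kalai--Sarkaria Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kalai and Sarkaria conjectured that if a simplicial complex embeds in the $(d-1)$-sphere, then its algebraic shifting is contained in that of the boundary of a cyclic $d$-polytope. We determine the characteristics in which this is true.
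\begin{itemize}
\item In characteristics $0$ and $2$ the conjecture holds for every $d$, for exterior and for symmetric shifting, and for arbitrary topological embeddings. It is enough that the mod $2$ Van Kampen obstruction vanishes.
\item In every odd characteristic it fails for both shiftings, already in the $6$-sphere. There are simplicial spheres without the weak Lefschetz property in that characteristic.
\end{itemize}
The method extends to topological embeddings into $2k$-manifolds, where it proves K\"uhnel's generalized Heawood inequality.
\end{abstract}

\section{The Kalai--Sarkaria conjecture}

\subsection{Background}
Let $K$ be a simplicial complex on the vertex set $[n]$, with geometric realization $\|K\|$ and with $f_i(K)$ faces of dimension $i$. We write $\Delta^e(K)$ and $\Delta^s(K)$ for its exterior and symmetric algebraic shifting, and $\Delta(K)$ for either. Both depend on the characteristic of the field. Let $\Delta(d)$ be the pure complex on the positive integers whose facets are the $d$-sets $G$ such that
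\begin{equation}\label{eq:facet}
i+i'>d+2\quad\text{for any two distinct } i,i'\notin G .
\end{equation}
For $n>d$, its restriction $\Delta(d,n)$ to $[n]$ is the shifting of the boundary $C(d,n)$ of the cyclic $d$-polytope with $n$ vertices; see \cite[Section 4.1]{Nevo}.

\begin{conj}[Kalai, Sarkaria; {\cite[Conjecture 27]{Kalai}}]\label{conj:KS}
If $\|K\|$ embeds in $S^{d-1}$, then $\Delta(K)\subseteq\Delta(d)$.
\end{conj}

This strengthening of the $g$-conjecture for spheres is a central goal of Nevo's thesis \cite[Conjecture 5.1.1]{Nevo}. Nevo proved it for planar graphs, for both shiftings, by means of graph minors \cite[Theorem 3.6.1]{Nevo}. He also pursued Sarkaria's proposal to approach the general case through Van Kampen's obstruction.

The hard Lefschetz theorem for spheres has since been obtained in characteristics $0$ and $2$, by Adiprasito \cite{Adi} and by Papadakis and Petrotou \cite{PP}; see also \cite{APP,KX}. It gives the symmetric case of Conjecture~\ref{conj:KS} for subcomplexes of triangulated spheres, and hence for PL embeddings \cite{AP}. Topological embeddings are left open in \cite{Adi}; see \cite{HNS} for a recent discussion of this theorem and of the Van Kampen approach. For exterior shifting, Murai \cite{Murai} proved the conjecture for strongly edge decomposable spheres. As far as we know, the exterior case was open even for simplicial spheres.

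\subsection{Statement of results}
Let $\Sm^d(K)$ be the $d$-th Smith class of the deleted join of $K$, that is, the mod $2$ Van Kampen obstruction to embedding $K$ in $S^{d-1}$ (Section~\ref{sec:VK}). An \emph{$\FF_2$-homology sphere} is a pure complex in which the link of each face, the empty one included, has the $\FF_2$-homology of a sphere of the dimension of that link.

\begin{thm}\label{thm:main}
Let $d\geq1$ and suppose that $\Sm^d(K)=0$. This holds if $\|K\|$ embeds topologically in $S^{d-1}$, and also if $K$ is an $\FF_2$-homology $(d-1)$-sphere. Then, in characteristics $0$ and $2$,
$$\Delta^e(K)\subseteq\Delta(d)\qquad\text{and}\qquad\Delta^s(K)\subseteq\Delta(d).$$
\end{thm}

\begin{cor}\label{cor:main}
(a) If $\Sm^d(K)=0$ and $n>d$, then $f_i(K)\leq f_i(C(d,n))$ for all $i$.

(b) If $\Sm^{2k+1}(K)=0$, then $f_k(K)\leq(k+2)f_{k-1}(K)$.

(c) Let $K$ be an $\FF_2$-homology $(d-1)$-sphere, $d\geq2$, and let $S(d,n)$ be a stacked $(d-1)$-sphere with $n$ vertices. In characteristics $0$ and $2$,
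$\Delta^e(S(d,n))\subseteq\Delta^e(K)\subseteq\Delta(d,n)$.
\end{cor}

For PL embeddings (b) is due to Adiprasito \cite{Adi}. The present form also covers, for instance, topological embeddings of $2$-complexes in $\RR^4$. Part (c) settles the exterior case of Conjecture 4.1.2(1) and of Problem 2 in Section 4.7 of \cite{Nevo}, in these characteristics.

\begin{thm}\label{thm:manifold}
Let $k\geq1$, and suppose that $\|K\|$ embeds topologically in a topological $2k$-manifold $M$ without boundary. In characteristics $0$ and $2$, and for both shiftings, at most $\binom{2k+1}{k}\beta_k(M;\FF_2)$ of the $(k+1)$-sets in $\Delta(K)$ are disjoint from $[k+2]$. Hence
$$f_k(K)\leq(k+2)f_{k-1}(K)+\binom{2k+1}{k}\beta_k(M;\FF_2).$$
If $K$ is the $k$-skeleton of the simplex with $n\geq k+2$ vertices, then
$\binom{n-k-2}{k+1}\leq\binom{2k+1}{k}\beta_k(M;\FF_2)$.
\end{thm}

The last inequality was conjectured by K\"uhnel \cite{Kuhnel}, for $(k-1)$-connected $M$. Bounds of this form for subcomplexes of triangulated manifolds are in \cite{Adi}. Weaker bounds were obtained by topological methods in \cite{PT,DS}.

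The restriction on the characteristic cannot be relaxed.

\begin{thm}\label{thm:odd}
For every odd prime $p$ and every $k\geq3$ there is a $k$-dimensional subcomplex $K$ of a simplicial $2k$-sphere $\Sigma$ such that, in characteristic $p$,
$$\Delta^e(K)\not\subseteq\Delta(2k+1)\qquad\text{and}\qquad\Delta^s(K)\not\subseteq\Delta(2k+1).$$
Moreover, let $F$ be a field of characteristic $p$, let $A$ be the quotient of $F[\Sigma]$ by any linear system of parameters, and let $\ell\in A_1$. Then $\ell:A_k\to A_{k+1}$ is neither injective nor surjective.
\end{thm}

\noindent\textbf{Remark}: The last assertion contradicts the hard Lefschetz theorem over \emph{arbitrary} infinite fields announced in \cite{APP}, and quoted in that generality in \cite{AHKKS}. It does not affect characteristics $0$ and $2$. No Lefschetz theorem is used in our proofs.
\medskip

To prove Theorem~\ref{thm:main} we place the vertices on the moment curve, where the two shiftings lead to the same linear algebra (Section~\ref{sec:moment}). A forbidden face then yields a stress. From the stress we build a cycle in the deleted join, and we compute the Smith class on it explicitly (Section~\ref{sec:stress}). The value is nonzero because a certain quadratic form in characteristic $2$ is anisotropic.

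The use of anisotropy in characteristic $2$ is the idea of Papadakis and Petrotou \cite{PP}. It was carried out on the moment curve, for face rings of homology manifolds, by Adiprasito, Hou, Kiyohara, Koizumi and Stephenson \cite{AHKKS}. Our quadratic form does not need an ambient triangulation.

\section{Basic definitions and concepts}

\subsection{Basics of algebraic shifting}
We follow \cite{Kalai,Nevo}. Over a field $F$, let $\bigwedge K$ be the exterior face ring, with generators $e_1,\dots,e_n$, and let $F[K]=F[x_1,\dots,x_n]/I_K$ be the face ring. Take generic bases $\xi_1,\dots,\xi_n$ and $y_1,\dots,y_n$ of their degree one parts, extending $F$ if necessary.

The sets $S$ for which $\xi_S=\bigwedge_{i\in S}\xi_i$ is not spanned by the lexicographically earlier $\xi_R$ form $\Delta^e(K)$. This is a shifted complex with the same $f$-vector as $K$. The same greedy rule, applied to the monomials in the $y_i$ in each degree of $F[K]$ and starting from the power of $y_1$, gives an order ideal of monomials $\GIN(K)$. A set $\{s_1<\dots<s_m\}$ with $m\leq\dim K+1$ belongs to $\Delta^s(K)$ iff $\prod_i y_{s_i+m-i}\in\GIN(K)$. In any characteristic, both families are closed under deleting the least element of a set.

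For $a\geq0$ and $1\leq b\leq m$ put
$$\T(m,a,b)=\Big\{S\in\binom{[n]}{m}:\ S\cap[a]=\emptyset,\ \{a+1,\dots,a+b\}\not\subseteq S\Big\}.$$
In particular $\T(m,a,1)$ consists of the $m$-sets disjoint from $[a+1]$. The family $\T(m,a,b)$ is a final lexicographic segment. It corresponds to the monomials of degree $m$ outside the ideal $(y_1,\dots,y_{a+m-1},y_{a+m}^b)$, which form a final segment too. It is disjoint from $\Delta(K)$ unless $a+m\leq n$ and $m\leq\dim K+1$, and in that range the definitions give
\begin{align}
|\Delta^e(K)\cap\T(m,a,b)|&=\dim\Big(\bigwedge K/(\xi_1,\dots,\xi_a,\ \xi_{a+1}\wedge\dots\wedge\xi_{a+b})\Big)_m,\label{eq:ext}\\
|\Delta^s(K)\cap\T(m,a,b)|&=\dim\Big(F[K]/(y_1,\dots,y_{a+m-1},\ y_{a+m}^b)\Big)_m.\label{eq:sym}
\end{align}

\begin{lem}\label{lem:Delta}
(a) Let $S\subseteq[n]$, $|S|\leq d$ and $S\notin\Delta(d)$. Then for some $0\leq j<d/2$ the $d-j$ largest elements of $S$ form a member of $\T(d-j,j+1,d-2j)$.

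(b) No $(k+1)$-set disjoint from $[k+2]$ belongs to $\Delta(2k+1)$.
\end{lem}
\begin{pf}
(a) Extend $S$ to a $d$-set $G$ by adding the least positive integers not in $S$. Let $j+1$ be the least positive integer outside $G$. Then $G\setminus[j]$ consists of the $d-j$ largest elements of $S$, and it avoids $[j+1]$. Since $G$ violates (\ref{eq:facet}), it misses some $i'$ with $j+2\leq i'\leq d-j+1$. This gives the claim.

(b) A $(2k+1)$-set containing such a set misses two elements of $[k+2]$, so it violates (\ref{eq:facet}).
\end{pf}

\subsection{Van Kampen's obstruction}\label{sec:VK}
Cohomology in this subsection has $\FF_2$ coefficients. Let $X$ be a finite cell complex with a free cellular involution $\tau$, and let $w\in H^1(X/\tau)$ be the class of the double cover. Cochains of $X/\tau$ are the same as symmetric cochains of $X$. In the exact sequence
$$0\to C^*(X/\tau)\to C^*(X)\xrightarrow{\,1+\tau\,}C^*(X/\tau)\to0$$
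the connecting homomorphism is multiplication by $w$. It is injective on $H^i(X/\tau)$ when $H^i(X)=0$. As $X$ is finite dimensional,
\begin{equation}\label{eq:gysin}
H^i(X)=0\ \text{ for all } i\geq q\quad\Longrightarrow\quad H^i(X/\tau)=0\ \text{ for all } i\geq q.
\end{equation}

The \emph{deleted join} $K_*$ has a face $S\uplus T$ for each ordered pair of disjoint faces $S,T\in K$, and $\tau$ exchanges $S$ and $T$. The Smith class is $\Sm^q(K)=w^q\in H^q(K_*/\tau)$. We write $\antist(S,K)=\{T\in K:T\cap S=\emptyset\}$. If $K$ is an $\FF_2$-homology sphere and $S$ is a nonempty face, then $\antist(S,K)$ is $\FF_2$-acyclic by Alexander duality. The facts in the rest of this subsection are standard.

\begin{lem}\label{lem:Smith}
(a) If $\|K\|$ embeds in $S^{d-1}$, or if $K$ is an $\FF_2$-homology $(d-1)$-sphere, then $\Sm^d(K)=0$.

(b) If $\Sm^d(K)=0$, then $\dim K<d$, and $\Sm^{d+b-1}(K*\partial\sigma)=0$ for a simplex $\sigma$ with $b\geq1$ vertices.
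\end{lem}
\begin{pf}
(a) Let $\iota$ be an embedding into the unit sphere of $\RR^d$. The map $\lambda x\oplus(1-\lambda)y\mapsto\lambda\iota(x)-(1-\lambda)\iota(y)$ has no zero on $\|K_*\|$. It gives an equivariant map to $S^{d-1}$, so $w^d=0$.

For a homology sphere, filter the augmented chains of $K_*$ by $|S|$. The graded pieces are the augmented chain complexes of the $\antist(S,K)$, and only $S=\emptyset$ contributes homology. So $K_*$ has the homology of $S^{d-1}$, and (\ref{eq:gysin}) applies.

(b) The deleted join of a $d$-simplex is the antipodal $d$-sphere, on whose quotient $w^d\neq0$. This gives $\dim K<d$. The second claim is trivial for $b=1$. For $b\geq2$ we have $\Sm^{b-1}(\partial\sigma)=0$ by (a). The space $(K*\partial\sigma)_*=K_**(\partial\sigma)_*$ is covered by two invariant open sets which retract equivariantly onto the two factors. The class $w^d$ vanishes on the quotient of one of them and $w^{b-1}$ on the quotient of the other. Hence their product is zero.
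\end{pf}

To evaluate Smith classes we use alternating simplices, as in Ky Fan's lemma. Define a $q$-cochain $\alpha_q$ on $K_*$ as follows. If $S\cup T=\{v_0<\dots<v_q\}$, then $\alpha_q(S\uplus T)=1$ when $S=\{v_0,v_2,v_4,\dots\}$, and $\alpha_q(S\uplus T)=0$ otherwise. Then
\begin{equation}\label{eq:alpha}
(1+\tau)\alpha_0=1,\qquad\delta\alpha_q=(1+\tau)\alpha_{q+1}.
\end{equation}
Indeed, read a face as a word in two letters. An alternating word has exactly one deletion which gives an alternating word with a prescribed first letter. Any other word has zero or two such deletions.

By (\ref{eq:alpha}), $(1+\tau)\alpha_q$ represents $w^q$. A symmetric $q$-cycle $c$ of $K_*$, over any field of characteristic $2$, is the transfer of a cycle $\bar c$ of $K_*/\tau$, and
\begin{equation}\label{eq:eval}
\alpha_q(c)=\langle\Sm^q(K),\bar c\rangle .
\end{equation}

\section{Shifting and the moment curve}\label{sec:moment}
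Let $t_1,\dots,t_n$ be distinct elements of a field $F$. For $a\geq0$ put
$$\theta_a=\sum_v t_v^a x_v,\qquad\phi_a=\sum_v t_v^a e_v .$$
A \emph{functional of degree $m$} is a linear functional on the degree $m$ part of the polynomial ring, or of the exterior algebra. It \emph{kills} a homogeneous element if it vanishes on all degree $m$ multiples of that element. It is \emph{supported on $K$} if it kills the monomials of the non-faces of $K$. Thus a stress on $K$ is a functional on the polynomial ring which is supported on $K$ and kills some given linear forms.

For graphs, Crespo Ruiz and Santos \cite{CS} showed that rigidity and hyperconnectivity agree on the moment curve. The following is a version for all dimensions. The underlying linear map is the classical Wronskian isomorphism.

\begin{prop}\label{prop:dict}
(a) For $a\geq0$, $1\leq b\leq m$ and $a+m\leq n$, the degree $m$ parts of
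$$\bigwedge K/(\phi_0,\dots,\phi_{a-1},\ \phi_a\wedge\dots\wedge\phi_{a+b-1})\quad\text{and}\quad F[K]/(\theta_0,\dots,\theta_{a+m-2},\ \theta_{a+m-1}^b)$$
have the same dimension.

(b) A functional of degree $m\geq 1$ which kills $\theta_0,\dots,\theta_{m-2}$ and vanishes on all squarefree monomials is zero.
\end{prop}
\begin{pf}
Let $\pi_v=\prod_{u\neq v}(t_v-t_u)$. By interpolation, each function on $[n]^m$ is uniquely of the form
$$(v_1,\dots,v_m)\mapsto\frac{\Psi(t_{v_1},\dots,t_{v_m})}{\pi_{v_1}\cdots\pi_{v_m}},$$
where $\Psi(X_1,\dots,X_m)$ has degree less than $n$ in each variable. Lagrange's formula says that $\sum_v t_v^i/\pi_v$ is $0$ for $i<n-1$ and $1$ for $i=n-1$. For $\Psi$ in one variable, put $L_c(\Psi)=\sum_v t_v^c\Psi(t_v)/\pi_v$. It follows that $L_0,\dots,L_{c-1}$ vanish on $\Psi$ iff $\deg\Psi\leq n-1-c$. On such polynomials, $L_{c+i}$ is the coefficient of $X^{n-1-c-i}$ plus a fixed combination of the $i$ higher coefficients.

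Put $D=n-a-m$. We describe the duals of both spaces in (a), ignoring the support at first.

A functional $\omega$ on the polynomial ring gives the function $\omega(x_{v_1}\cdots x_{v_m})$, and hence a symmetric polynomial $\Phi$. It kills $\theta_0,\dots,\theta_{a+m-2}$ and $\theta_{a+m-1}^b$ iff
\begin{equation}\label{eq:Phi}
\Phi\text{ has degree}\leq D\text{ in each variable, and the coefficient of }X_1^D\cdots X_b^D\text{ is }0.
\end{equation}
This coefficient is a polynomial in the remaining variables.

A functional $z$ on the exterior algebra gives the function $z(e_{v_1}\wedge\dots\wedge e_{v_m})$. Its polynomial $Z$ is a linear combination of alternants $\det(X_i^{r_j})$. Equivalently, $Z=V\Phi$, where $V=\prod_{i<j}(X_i-X_j)$ and $\Phi$ is symmetric of degree at most $n-m$ in each variable. Now $z$ kills $\phi_0,\dots,\phi_{a-1}$ iff $Z$ has degree at most $D+m-1$ in each variable, that is, iff $\Phi$ has degree at most $D$ in each variable. Assume this. No monomial of $Z$ has two equal exponents, so applying $L_a,\dots,L_{a+b-1}$ to the first $b$ variables extracts the coefficient of $X_1^{D+m-1}\cdots X_b^{D+m-b}$. Taking leading coefficients one variable at a time, we see that this is $V(X_{b+1},\dots,X_m)$ times the coefficient of $X_1^D\cdots X_b^D$ in $\Phi$. So the exterior conditions are also equivalent to (\ref{eq:Phi}).

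It remains to compare supports. The functional $z$ is supported on $K$ iff $\Phi$ vanishes at $(t_v)_{v\in S}$ for every non-face $S$ of size $m$. For $\omega$ we need in addition the vanishing at tuples with repetitions whose underlying set $R$ is a non-face. This follows from the first condition. Indeed, substitute $(t_v)_{v\in R}$ for $r=|R|$ of the variables of $\Phi$, and multiply by the Vandermonde polynomial in the other $m-r$ variables. The product has degree less than $n-r$ in each variable and vanishes on the grid $\{t_v:v\notin R\}^{m-r}$. So it is zero. This proves (a).

The same argument with $R=\emptyset$ proves (b) for $m\leq n$. For $m>n$ the forms $\theta_0,\dots,\theta_{m-2}$ span all linear forms, and (b) is clear.
\end{pf}

\begin{cor}\label{cor:special}
Let $F$ have characteristic $p>0$. For both shiftings, in characteristic $p$ and in characteristic $0$,
$$|\Delta(K)\cap\T(m,a,b)|\leq\dim\big(F[K]/(\theta_0,\dots,\theta_{a+m-2},\theta_{a+m-1}^b)\big)_m .$$
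\end{cor}
\begin{pf}
The right hand sides of (\ref{eq:ext}) and (\ref{eq:sym}) are coranks of matrices whose entries are integer polynomials in the coefficients of the linear forms. A minor which is nonzero after the substitution $\xi_i\mapsto\phi_{i-1}$, $y_i\mapsto\theta_{i-1}$ is a nonzero polynomial both over $\ZZ$ and modulo $p$. So the substitution cannot lower the corank. Now use Proposition~\ref{prop:dict}(a).
\end{pf}

\section{Stresses and Van Kampen's obstruction}\label{sec:stress}
In this section and the next, $F=\FF_2(t_1,\dots,t_n)$, where the $t_v$ are independent variables. For a set $S$ we write $x_S=\prod_{v\in S}x_v$, $t_S=\prod_{v\in S}t_v$, and $V_S=\prod_{u<v\text{ in }S}(t_u-t_v)$.

For a polynomial $g$, let $g^{[2]}$ be obtained by squaring its coefficients. This is a ring homomorphism. For a functional $\omega$, let $\omega^{[2]}$ be the functional obtained by squaring its values on the monomials. Then $\omega^{[2]}(g^{[2]})=\omega(g)^2$. In particular, if $\omega$ kills $g$ then $\omega^{[2]}$ kills $g^{[2]}$.

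\subsection{The cycle of a stress}
Let $m\geq1$ and let $g_a=\sum_v g_{a,v}x_v$, $1\leq a\leq2m$, be arbitrary linear forms in $x_1,\dots,x_N$. Put $g_a\circ g_{a'}=\sum_v g_{a,v}g_{a',v}x_v$, and define a polynomial of degree $m$ by
$$\haf(g_1,\dots,g_{2m})=\sum_{P}\ \prod_{\{a,a'\}\in P}g_a\circ g_{a'},$$
where $P$ runs over the perfect matchings of $[2m]$. For $m$-sets $S,T$, let $\det(S,T)$ be the determinant of the matrix $(g_{a,v})$ with columns listed by $S$ and then by $T$. It is zero if $S$ meets $T$. For functionals $\omega,\omega'$ of degree $m$ define a $(2m-1)$-chain in the deleted join of the simplex on $[N]$:
$$c(\omega,\omega')=\sum_{S\cap T=\emptyset}\omega(x_S)\,\omega'(x_T)\det(S,T)\ S\uplus T,\qquad c(\omega)=c(\omega,\omega).$$
If $\omega$ is supported on a complex $L$, then $c(\omega)$ is a chain of $L_*$.

\begin{prop}\label{prop:identity}
If $\omega$ kills $g_1,\dots,g_{2m}$, then $c(\omega)$ is a symmetric cycle, and
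\begin{equation}\label{eq:identity}
\alpha_{2m-1}(c(\omega))=\omega^{[2]}\big(\haf(g_1,\dots,g_{2m})\big).
\end{equation}
\end{prop}
\begin{pf}
Let $\omega$ and $\omega'$ kill all the $g_a$. For $|R|=m-1$, the coefficient of $R\uplus T$ in $\partial c(\omega,\omega')$ is
$$\omega'(x_T)\sum_v\omega(x_Rx_v)\det(R,v,T).$$
We may sum over all $v$, since the determinant vanishes for $v\in R\cup T$. The determinant is linear in the column of $v$, and $\sum_v\omega(x_Rx_v)g_{a,v}=\omega(x_Rg_a)=0$. So the coefficient is zero. The same holds with the two sides exchanged. Thus $c(\omega,\omega')$ is a cycle, and clearly $\tau c(\omega,\omega')=c(\omega',\omega)$. By (\ref{eq:alpha}),
$$\alpha_{2m-1}\big(c(\omega,\omega')+c(\omega',\omega)\big)=(\delta\alpha_{2m-2})\big(c(\omega,\omega')\big)=0 .$$
Hence the left hand side of (\ref{eq:identity}) is additive in $\omega$. So is the right hand side, and both are homogeneous of degree $2$. It is therefore enough to check (\ref{eq:identity}) on a spanning set.

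Our functionals form the dual of the space of degree $m$ forms on the subspace $W=\{\lambda\in F^N:g_a(\lambda)=0\text{ for all }a\}$. As $F$ is infinite, they are spanned by the evaluations at points of $W$. Let $\omega$ be the evaluation at $\lambda\in W$, and put $r_{a,v}=g_{a,v}\lambda_v$, so that $\sum_v r_{a,v}=0$. Each $2m$-set $U$ has exactly one splitting on which $\alpha_{2m-1}$ is $1$. Therefore
$$\alpha_{2m-1}(c(\omega))=\sum_{|U|=2m}\det(r_{a,v})_{v\in U}=\sum_{\substack{\nu:[2m]\to[N]\\ \text{injective}}}\ \prod_a r_{a,\nu(a)} .$$
By M\"obius inversion on the lattice of set partitions $P$ of $[2m]$, this equals
$$\sum_P\ \prod_{B\in P}\Big((-1)^{|B|-1}(|B|-1)!\sum_v\prod_{a\in B}r_{a,v}\Big).$$
A block of size $1$ contributes $\sum_v r_{a,v}=0$. A block of size at least $3$ has an even coefficient. Only the perfect matchings remain, and a block $\{a,a'\}$ contributes $\sum_v g_{a,v}g_{a',v}\lambda_v^2$. Since $\omega^{[2]}$ is the evaluation at $(\lambda_v^2)_v$, this is the right hand side of (\ref{eq:identity}).
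\end{pf}

\noindent\textbf{Remark}: Equation (\ref{eq:identity}) is similar in form to the Parseval--Rayleigh identities for the volume map of a Gorenstein ring; see \cite{AKOPP}. Here the Smith class takes the place of the volume map.
\medskip

On the moment curve the right hand side of (\ref{eq:identity}) is diagonal. For $\omega$ of degree $m$ put
$$Q(\omega)=\sum_{|S|=m}\big(\omega(x_S)V_S^2\big)^2\,t_S .$$

\begin{lem}\label{lem:aniso}
Let $\omega$ be a functional of degree $m\geq1$.

(a) Let $\eta_a=\sum_v\gamma_vt_v^ax_v$, where $\gamma_v\in F$. If $\omega$ kills $\eta_0,\dots,\eta_{2m-3}$, then
$$\omega^{[2]}\big(\haf(\eta_0,\dots,\eta_{2m-1})\big)=\sum_{|S|=m}\Big(\omega(x_S)V_S^2\prod_{v\in S}\gamma_v\Big)^2t_S .$$

(b) If $\omega\neq0$ kills $\theta_0,\dots,\theta_{2m-3}$, then $\omega^{[2]}\big(\haf(\theta_0,\dots,\theta_{2m-1})\big)=Q(\omega)\neq0$.
\end{lem}
\begin{pf}
(a) For $0\leq a<a'<m$ we have $\eta_{2a}\circ\eta_{2a'}=\eta_{a+a'}^{[2]}$, which $\omega^{[2]}$ kills. So only the matchings of the even indices with the odd indices contribute. By the Cauchy--Binet formula their sum is
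$$\det\Big(\sum_v\gamma_v^2\,t_v^{2a+2a'+1}x_v\Big)_{0\leq a,a'<m}=\sum_{|S|=m}V_S^4\,t_S\,x_S\prod_{v\in S}\gamma_v^2 .$$
Apply $\omega^{[2]}$.

(b) The equality is (a) with all $\gamma_v=1$. The monomials $t_S$ are linearly independent over the subfield $\FF_2(t_1^2,\dots,t_n^2)$ of squares. Hence $Q(\omega)=0$ would force $\omega(x_S)=0$ for all $S$, and then $\omega=0$ by Proposition~\ref{prop:dict}(b).
\end{pf}

\subsection{Proof of Theorem \ref{thm:main}}
To reach degrees above the middle we take a join with the boundary of a simplex, as in \cite[Section 4.5]{Nevo}. The linear forms that arise are not generic, which Proposition~\ref{prop:identity} allows.

\begin{lem}\label{lem:join}
Suppose that $\Sm^d(K)=0$ and $2m=d+b$ with $b\geq1$. Let $\ell_1,\dots,\ell_b$ be linear forms. If $\omega$ has degree $m$, is supported on $K$, and kills $\theta_0,\dots,\theta_{d-1}$ and the product $\ell_1\cdots\ell_b$, then
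$$\omega^{[2]}\big(\haf(\theta_0,\dots,\theta_{d-1},\ell_1,\dots,\ell_b)\big)=0 .$$
\end{lem}
\begin{pf}
Let $\sigma=\{n+1,\dots,n+b\}$ and $L=K*\partial\sigma$. Extend $\omega$ to a functional $\tilde\omega$ in $n+b$ variables by the substitution $x_{n+i}\mapsto\ell_i$. Then $\tilde\omega$ is supported on $L$, and it kills the $2m$ forms
$$\theta_0,\dots,\theta_{d-1},\ \ell_1+x_{n+1},\dots,\ell_b+x_{n+b}.$$
Each new variable occurs in only one of these forms, so their $\haf$ is the polynomial in the statement. By Lemma~\ref{lem:Smith}(b), $\Sm^{2m-1}(L)=0$. So $\alpha_{2m-1}(c(\tilde\omega))=0$ by (\ref{eq:eval}), and Proposition~\ref{prop:identity} gives the claim.
\end{pf}

\begin{thm}\label{thm:surj}
If $\Sm^d(K)=0$, then for every $0\leq j<d/2$,
$$\big(F[K]/(\theta_0,\dots,\theta_{d-1},\theta_d^{\,d-2j})\big)_{d-j}=0 .$$
\end{thm}
\begin{pf}
We first show that
\begin{equation}\label{eq:middle}
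F[K]/(\theta_0,\dots,\theta_d)\ \text{ vanishes in all degrees greater than } d/2 .
\end{equation}
It is enough to treat the degree $m=\lfloor d/2\rfloor+1$. Let $\omega$ have this degree, be supported on $K$, and kill $\theta_0,\dots,\theta_d$. Apply Lemma~\ref{lem:join} with the one or two forms $\theta_d,\dots,\theta_{2m-1}$ as the $\ell_i$. It gives $\omega^{[2]}(\haf(\theta_0,\dots,\theta_{2m-1}))=0$. As $2m-3<d$, Lemma~\ref{lem:aniso}(b) shows that $\omega=0$. This proves (\ref{eq:middle}).

Now put $b=d-2j$. Let $\omega$ have degree $d-j$, be supported on $K$, and kill $\theta_0,\dots,\theta_{d-1}$ and $\theta_d^b$. Put $q=\lfloor b/2\rfloor$, and for $0\leq i\leq q$ define $\omega_i(g)=\omega(\theta_d^ig)$. The degree of $\omega_q$ is $m'=\lceil d/2\rceil$.

If two arguments of $\haf$ are equal, the matchings which do not match them to each other cancel in pairs. Thus $\haf(\dots,g,g)=g^{[2]}\haf(\dots)$. Lemma~\ref{lem:join} with $\ell_1=\dots=\ell_b=\theta_d$ therefore gives
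$$0=\omega^{[2]}\Big(\big(\theta_d^{[2]}\big)^q\haf(\theta_0,\dots,\theta_{2m'-1})\Big)=\omega_q^{[2]}\big(\haf(\theta_0,\dots,\theta_{2m'-1})\big).$$
By Lemma~\ref{lem:aniso}(b), $\omega_q=0$. If $i<q$ and $\omega_{i+1}=0$, then $\omega_i$ is supported on $K$, kills $\theta_0,\dots,\theta_d$, and has degree greater than $d/2$. So $\omega_i=0$ by (\ref{eq:middle}). By descending induction, $\omega=\omega_0=0$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:main}]
The two sufficient conditions for $\Sm^d(K)=0$ are Lemma~\ref{lem:Smith}(a). By Lemma~\ref{lem:Smith}(b), the sets in $\Delta(K)$ have at most $d$ elements. By Theorem~\ref{thm:surj} and Corollary~\ref{cor:special}, $\Delta(K)$ is disjoint from $\T(d-j,j+1,d-2j)$ for all $0\leq j<d/2$. As $\Delta(K)$ is closed under deleting least elements, Lemma~\ref{lem:Delta}(a) gives $\Delta(K)\subseteq\Delta(d)$.
\end{pf}

\begin{pf}[Proof of Corollary \ref{cor:main}]
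Part (a) holds because $\Delta^e$ preserves the $f$-vector. In (b), Lemma~\ref{lem:Delta}(b) shows that each $k$-face of $\Delta^e(K)$ is obtained from a $(k-1)$-face by adding an element of $[k+2]$.

In (c) only the first inclusion is left. As $K$ is Cohen--Macaulay, $\Delta^e(K)$ is pure \cite{Kalai}. In a pure shifted $(d-1)$-complex, $h_d$ counts the facets which miss $1$, and $h_{d-1}$ counts those which contain $1$ and miss $2$. By the Dehn--Sommerville relations these numbers are $1$ and $n-d$. The only such facets in $\Delta(d,n)$ are $\{2,\dots,d+1\}$ and $\{1,3,\dots,d,v\}$ with $d<v\leq n$. So all of them lie in $\Delta^e(K)$. They generate the shifted complex $\Delta^e(S(d,n))$, by \cite[Example 2.1.8]{Nevo}.
\end{pf}

\section{Shifting and embedding into manifolds}
\begin{pf}[Proof of Theorem \ref{thm:manifold}]
Let $m=k+1$, and let $\iota:\|K\|\to M$ be the embedding. Let $\Omega$ be the space of functionals of degree $m$ which are supported on $K$ and kill $\theta_0,\dots,\theta_{2m-1}$. By Corollary~\ref{cor:special} for $\T(m,m,1)$, the first assertion follows from
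\begin{equation}\label{eq:Omega}
\dim\Omega\leq\binom{2k+1}{k}\beta_k(M;\FF_2).
\end{equation}
The bound on $f_k$ then follows as in Corollary~\ref{cor:main}(b). The last assertion follows because a skeleton of a simplex is its own shifting.

For $\omega\in\Omega$ and an $m$-subset $I$ of $\{0,\dots,2m-1\}$, put
$$z^I=\sum_{|S|=m}\omega(x_S)\det(t_v^a)_{a\in I,\,v\in S}\ S .$$
As in Proposition~\ref{prop:identity}, this is a $k$-cycle of $K$. Let $\mathcal I$ be the family of those $I$ which contain $2m-1$, so that $|\mathcal I|=\binom{2k+1}{k}$. We claim that the intersection numbers in $M$ satisfy
\begin{equation}\label{eq:intersection}
\sum_{I\in\mathcal I}\iota_*[z^I]\cdot\iota_*[z^{I^c}]=Q(\omega).
\end{equation}
Given this, Lemma~\ref{lem:aniso}(b) shows that the linear map $\Omega\to H_k(M;F)^{\mathcal I}$, $\omega\mapsto(\iota_*[z^I])_I$, is injective. This proves (\ref{eq:Omega}).

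Let $U$ be the mod $2$ Thom class of the diagonal in $M\times M$. The left hand side of (\ref{eq:intersection}) is the value of $(\iota\times\iota)^*U$ on the cycle $\zeta=\sum_{I\in\mathcal I}z^I\times z^{I^c}$ of $K\times K$. By Laplace expansion, the coefficient of the cell $S\times T$ in $\zeta$ is
$$\omega(x_S)\,\omega(x_T)\sum_{u\in S}t_u^{2m-1}\,V(S\setminus u,T),$$
where $V(S\setminus u,T)$ is the Vandermonde determinant of the $2m-1$ parameters listed by $S\setminus u$ and by $T$. The sum over $u$ is zero if $|S\cap T|\geq2$. It equals $t_v^{2m-1}V_{S\cup T}$ if $S\cap T=\{v\}$.

Thus $\zeta$ is a cycle of the subcomplex $Y$ formed by the cells $S\times T$ with $|S\cap T|\leq1$. As $\iota$ is injective, the only points of $Y$ mapped to the diagonal are the points $(v,v)$, for vertices $v$. By excision, the value of $(\iota\times\iota)^*U$ on $\zeta$ is a sum of local terms, one for each $v$.

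The link of $(v,v)$ in $Y$ is the deleted join $\lk(v,K)_*$. Let $\zeta_v$ be the $(2k-1)$-cycle which $\zeta$ induces on it. Put $\omega_v(g)=\omega(x_vg)$. This functional has degree $k$ and kills the forms
$$\eta_a=\theta_{a+1}-t_v\theta_a=\sum_u(t_u-t_v)t_u^ax_u\qquad(0\leq a\leq2k-1).$$
The formula for the coefficients of $\zeta$ says that $\zeta_v=t_v^{2m-1}c(\omega_v)$, where $c$ is taken with respect to these $2k$ forms. In particular $\zeta_v$ is symmetric.

Realize the link as the boundary of a small symmetric neighborhood of $(v,v)$, and choose a chart of $M$ around $\iota(v)$. The direction of $\iota(x)-\iota(y)$ defines an equivariant map $\rho:\lk(v,K)_*\to S^{2k-1}$. The local term at $v$ is the coefficient of $[S^{2k-1}]$ in $\rho_*[\zeta_v]$. The transfer is natural and sends $[\RR P^{2k-1}]$ to $[S^{2k-1}]$. So this coefficient is $\langle w^{2k-1},\bar\zeta_v\rangle$, which is $\alpha_{2k-1}(\zeta_v)$ by (\ref{eq:eval}).

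Put $\pi_{v,S}=\prod_{u\in S\setminus v}(t_u-t_v)$, so that $V_S=\pi_{v,S}V_{S\setminus v}$. By Proposition~\ref{prop:identity} and Lemma~\ref{lem:aniso}(a),
$$\alpha_{2k-1}(\zeta_v)=t_v^{2m-1}\sum_{S\ni v}\big(\omega(x_S)V_{S\setminus v}^2\,\pi_{v,S}\big)^2t_{S\setminus v}=\sum_{S\ni v}\Big(\omega(x_S)V_S^2\,\frac{t_v^{m-1}}{\pi_{v,S}}\Big)^2t_S ,$$
where $|S|=m$. Lagrange's formula gives $\sum_{v\in S}t_v^{m-1}/\pi_{v,S}=1$. Summing over $v$ we obtain $Q(\omega)$, which proves (\ref{eq:intersection}).
\end{pf}

\section{Counterexamples in odd characteristic}
Van Kampen's obstruction has order at most $2$, so it does not detect odd torsion. Shifting in characteristic $p$ does detect $p$-torsion. The same tension was used by Avramidi, Okun and Schreve \cite{AOS} to disprove the mod $p$ Singer conjecture for odd $p$.

We use the following three results. The \emph{deleted product} $K_\times$ is the union of the cells $S\times T$ over the disjoint nonempty faces $S,T\in K$.

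\begin{thm}[Van Kampen, Shapiro, Wu; see \cite{FKT,Mel}]\label{thm:VK}
Let $\dim K=k\geq3$. Let $o(K)\in H^{2k}(K_\times/\tau;\ZZ)$ be the pullback of the generator of $H^{2k}(\RR P^\infty;\ZZ)\cong\ZZ/2$ under the map classifying the double cover. If $o(K)=0$, then $K$ has a PL embedding in $\RR^{2k}$.
\end{thm}

\begin{thm}[Adiprasito, Pat\'akov\'a \cite{AP}]\label{thm:AP}
If a finite complex $K$ has a PL embedding in a PL manifold, then some triangulation of that manifold contains $K$ as a subcomplex.
\end{thm}

\begin{thm}[Schenzel \cite{Sch}]\label{thm:Sch}
Let $M$ be a triangulated closed $(d-1)$-manifold, let $F$ be an infinite field, and let $\Theta$ be a linear system of parameters for $F[M]$. Then for $0\leq i\leq d$,
$$\dim(F[M]/(\Theta))_i=h_i(M)+\binom di\sum_{q=0}^{i-2}(-1)^{i-q}\dim\tilde H_q(M;F).$$
\end{thm}

\subsection{Skeleta of homology spheres}
\begin{prop}\label{prop:embed}
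For $k\geq3$, the $k$-skeleton $K$ of an $\FF_2$-homology $2k$-sphere $M$ has a PL embedding in $\RR^{2k}$.
\end{prop}
\begin{pf}
Choose a facet $G$ of $M$, and put $M_0=M\setminus\{G\}$ and $X=(M_0)_\times$. Filter the $\FF_2$-chains of $X$ by the dimension of the first factor. The spectral sequence has
$$E^1_{i,j}=\bigoplus_{S\in M_0,\ \dim S=i}H_j(\antist(S,M_0);\FF_2).$$
If $S$ meets $G$, then $\antist(S,M_0)=\antist(S,M)$ is acyclic. Otherwise $\antist(S,M_0)$ is obtained from the acyclic complex $\antist(S,M)$ by removing $G$. Its reduced homology is then one dimensional, generated by $\partial G$.

So only two rows of $E^1$ are nonzero. Row $0$ is the chain complex of $M_0$, and row $2k-1$ is the chain complex of $\antist(G,M)$. Both complexes have the homology of a point. Hence $X$ has the $\FF_2$-homology of $S^{2k-1}$.

By (\ref{eq:gysin}), $H^{2k}(X/\tau;\FF_2)=0$. By universal coefficients, the finitely generated group $H^{2k}(X/\tau;\ZZ)$ is therefore finite of odd order. So the generator of $H^{2k}(\RR P^\infty;\ZZ)$ pulls back to zero on $X/\tau$. Since $K_\times\subseteq X$, we get $o(K)=0$, and Theorem~\ref{thm:VK} applies.
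\end{pf}

\subsection{Proof of Theorem \ref{thm:odd}}
Let $P$ be a triangulation of the space obtained by attaching a $k$-cell to $S^{k-1}$ by a map of degree $p$. Embed $P$ piecewise linearly in $S^{2k+1}$, by general position. Let $M$ be the boundary of a regular neighborhood of $P$. It is a closed PL $2k$-manifold, and we fix a PL triangulation of it. By Mayer--Vietoris and Alexander duality, over any field,
$$\tilde H_i(M)\cong\tilde H_i(P)\oplus\tilde H^{2k-i}(P)\qquad(i<2k).$$
As $p$ is odd, $M$ is an $\FF_2$-homology sphere. In particular $h_k(M)=h_{k+1}(M)$. In characteristic $p$, however, $\tilde H_i(M)=0$ for $i\leq k-2$ and $\dim\tilde H_{k-1}(M)=1$. So for any linear system of parameters $\Theta$ over an infinite field $F$ of characteristic $p$, Theorem~\ref{thm:Sch} gives
\begin{equation}\label{eq:Sch}
\dim(F[M]/(\Theta))_i=h_i(M)\ \ (i\leq k),\qquad\dim(F[M]/(\Theta))_{k+1}=h_k(M)+\binom{2k+1}{k+1}.
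\end{equation}

Let $K$ be the $k$-skeleton of $M$. By Proposition~\ref{prop:embed} and Theorem~\ref{thm:AP}, $K$ is a subcomplex of a simplicial $2k$-sphere $\Sigma$. The rings $F[K]$ and $F[M]$ agree in degrees at most $k+1$. By Lemma~\ref{lem:Delta}(b), it is enough to find in each shifting of $K$ a $(k+1)$-set disjoint from $[k+2]$.

\medskip\noindent\textbf{Symmetric case}: By (\ref{eq:Sch}), no linear form maps degree $k$ of $F[M]/(\Theta)$ onto degree $k+1$. Hence
\begin{equation}\label{eq:nonzero}
\big(F[K]/(y_1,\dots,y_{2k+2})\big)_{k+1}\neq0
\end{equation}
for generic $y_i$. By (\ref{eq:sym}), $\Delta^s(K)$ meets $\T(k+1,k+1,1)$, as required.

By specialization, (\ref{eq:nonzero}) holds for any $2k+2$ linear forms over any field of characteristic $p$. Since $F[K]$ is a quotient of $F[\Sigma]$, the map $\ell:A_k\to A_{k+1}$ in the theorem is not surjective. Both spaces have dimension $h_k(\Sigma)=h_{k+1}(\Sigma)$, so it is not injective either.

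\medskip\noindent\textbf{Exterior case}: Work in characteristic $p$. Let $E^{(a)}=\bigwedge K/(\xi_1,\dots,\xi_a)$ and $s(i,a)=\dim E^{(a)}_i$. By (\ref{eq:ext}) we must show that $s(k+1,k+2)>0$.

Multiplication by $\xi_a$ induces a map $E^{(a)}_k\to E^{(a-1)}_{k+1}$ with cokernel $E^{(a)}_{k+1}$. After rescaling the $e_v$, multiplication by $\xi_1$ is the coboundary map of $K$. So for $a=1$ the kernel is $\tilde H^{k-1}(K)=\tilde H^{k-1}(M)$, which has dimension $1$. Summing over $a$ gives
\begin{equation}\label{eq:count}
s(k+1,k+2)\geq1+f_k(K)-\sum_{a=1}^{k+2}s(k,a).
\end{equation}

We bound $s(k,a)$ on the moment curve, over $F=\FF_p(t_1,\dots,t_n)$. Let $R^{(c)}=F[M]/(\theta_0,\dots,\theta_{c-1})$. Let $H(x)$ be the Hilbert series of $F[M]$, and put $G_c=(1-x)^cH(x)$. Let $N_i(x)$ be the Hilbert series of the kernel of multiplication by $\theta_i$ on $R^{(i)}$. The Hilbert series of $R^{(c)}$ is then
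$$G_c+\sum_{i<c}x(1-x)^{c-1-i}N_i(x).$$
The forms $\theta_0,\dots,\theta_{2k}$ are a system of parameters, as all their maximal minors are nonzero. So by (\ref{eq:Sch}), for $c=2k+1$ the sum has no term of degree at most $k$. The $N_i$ have nonnegative coefficients, so their lowest terms cannot cancel. Hence no $N_i$ with $i\leq2k$ has a term of degree less than $k$. It follows that $\dim R^{(c)}_k=[x^k]G_c$ for all $c\leq2k+1$. Corollary~\ref{cor:special} for $\T(k,a-1,1)$ now gives
$$s(k,a)\leq[x^k]G_{a+k-1}\qquad(1\leq a\leq k+2).$$

From $H(x)=\sum_if_{i-1}(M)x^i/(1-x)^i$ we get $f_k(K)=[x^{k+1}]G_k$. Also $[x^{k+1}]G_c-[x^k]G_c=[x^{k+1}]G_{c+1}$. So (\ref{eq:count}) telescopes to
$$s(k+1,k+2)\geq1+[x^{k+1}]G_{2k+2}=1+h_{k+1}(M)-h_k(M)=1 .$$
This completes the proof. \hfill$\square$

\section{Open problems}
\begin{enumerate}
\item Theorem~\ref{thm:odd} covers all odd $d\geq7$. For which other $d$ does Conjecture~\ref{conj:KS} fail in odd characteristic? For $d=5$ our argument breaks down, as Theorem~\ref{thm:VK} is false for $k=2$ \cite{FKT}.

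\item Can the sphere $\Sigma$ in Theorem~\ref{thm:odd} be the boundary of a polytope?

\item Suppose that $\Delta(K)$ contains the $k$-skeleton of the $(2k+2)$-simplex. Nevo \cite[Conjecture 5.3.5]{Nevo} conjectured that $K$ then has this skeleton as a minor. In odd characteristic this is false for $\Delta^e$ and $k\geq3$, by the proof of Theorem~\ref{thm:odd} and \cite[Corollary 5.3.2]{Nevo}. Is it true in characteristics $0$ and $2$?
\end{enumerate}

\end{document}
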